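\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,textwidth=425pt,textheight=650pt]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\sfr}{\mathfrak{s}}
\newcommand{\uG}{\underline{G}}
\newcommand{\oU}{\overline{U}}
\newcommand{\oN}{\overline{N}}
\newcommand{\la}{\langle}
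\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Ellipticity for Zariski dense subgroups]
{Ellipticity and discrete series for Zariski dense subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a Zariski dense discrete subgroup of a simple Lie group $G$ of real rank at least two, such that $L^2(G/\Gamma)$ is tempered. We determine the discrete series of $G/\Gamma$ and show that it is non-empty exactly when $G$ has a compact Cartan subgroup. We also give a necessary condition for discrete series on a tempered space $G/H$ with $H$ an arbitrary closed subgroup.
\end{abstract}

\maketitle

\section{Introduction}

Let $\uG$ be a connected semisimple algebraic group over $\R$, and let $G$ be the identity component of $\uG(\R)$. This article extends Harish-Chandra's criterion for the existence of discrete series from $G$ to its tempered quotients by Zariski dense discrete subgroups. We begin by placing the problem among general homogeneous spaces.

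\subsection{Homogeneous spaces}
For a closed subgroup $H\subset G$ let $L^2(G/H)$ be the representation of $G$ on square integrable half-densities. Its irreducible subrepresentations form the discrete series of $G/H$. The model for all existence results is the following.

\begin{theorem}[Harish-Chandra {\cite[Theorem 13]{HC1}}]\label{thm HC}
The discrete series of $G$ is non-empty if and only if $G$ has a compact Cartan subgroup.
\end{theorem}

For algebraic $H$, Kr\"otz, Kuit, Opdam and Schlichtkrull \cite{KKOS1, KKOS2} conjectured that $G/H$ has discrete series if and only if the elliptic elements have non-empty interior in $\hf^\perp$. For unimodular spaces the sufficiency was proved in \cite{DKKS} in the real spherical case, and in \cite{HO} in general.

The condition sees only the Lie algebra of $H$, and for a discrete subgroup it is the condition of Theorem \ref{thm HC}. As noted in \cite{HO}, cocompact lattices show that it is then no longer necessary. We ask what remains of it when $L^2(G/H)$ is tempered, i.e., weakly contained in $L^2(G)$.

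A first answer holds for every $H$. Let $\af$ be a maximal split abelian subspace of $\gf$, with Weyl group $W$, closed chamber $\af^+$ and Cartan projection $\mu:G\to\af^+$. The limit cone $\Lc_H$ consists of all limits of sequences $t_j\mu(h_j)$ with $h_j\in H$ and $t_j\searrow0$. Let $\bb_0\subset\af$ be the split part of a maximally compact Cartan subalgebra. Thus $\bb_0=0$ precisely when $G$ has a compact Cartan subgroup.

\begin{theorem}\label{thm closed}
Let $H\subset G$ be a closed subgroup such that $L^2(G/H)$ is tempered. If $G/H$ has discrete series, then $\bb_0\subset W\cdot\Lc_H$.
\end{theorem}

\subsection{Zariski dense subgroups}
Our main result needs no information about the limit cone. Nor does it assume that the subgroup is finitely generated or has a domain of discontinuity.

\begin{theorem}\label{thm main}
Assume that $\gf$ is simple of real rank at least two. Let $\Gamma\subset G$ be a Zariski dense discrete subgroup such that $L^2(G/\Gamma)$ is tempered, and let $\Gamma_c$ be its intersection with the center of $G$. An irreducible unitary representation of $G$ embeds in $L^2(G/\Gamma)$ if and only if it belongs to the discrete series of $G$ and is trivial on $\Gamma_c$. It then occurs with infinite multiplicity.

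In particular, $G/\Gamma$ has discrete series if and only if $G$ has a compact Cartan subgroup.
\end{theorem}

We shall see that no representation unitarily induced from $\Gamma$ has irreducible subrepresentations outside the discrete series of $G$. Moreover, its spectral measure is absolutely continuous on every series with one continuous parameter, see Theorem \ref{thm density}. Here is a geometric consequence, in which $K\subset G$ is a maximal compact subgroup.

\begin{cor}\label{cor forms}
Let $\Gamma$ be as in Theorem \ref{thm main} and torsion free. The space of square integrable harmonic $q$-forms on $\Gamma\backslash G/K$ is infinite dimensional if $G$ has a compact Cartan subgroup and $2q=\dim G/K$. In all other cases it is zero.
\end{cor}

Zariski density cannot be omitted. Take $G=\mathrm{SL}(3,\R)$, which has no compact Cartan subgroup, and a cocompact lattice $\Gamma$ in the Levi subgroup $H=\mathrm{GL}(2,\R)$. The space $G/H$ is tempered \cite{BK} and has discrete series \cite{FJ}. Both properties pass to $L^2(G/\Gamma)=\Ind_H^GL^2(H/\Gamma)$.

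By \cite{LWW}, temperedness of $L^2(G/\Gamma)$ is equivalent to the inequality $\psi_\Gamma\le\rho$ between Quint's growth indicator and the half sum of the positive roots. See \cite{EO} for examples. If the inequality is strict on $\af^+\setminus\{0\}$, then a dense set of matrix coefficients is square integrable and the `only if' part of Theorem \ref{thm main} is immediate. Maeda and Oshima \cite{MO} use square integrability in this way for reductive subgroups. The difficulty lies in the case where $\psi_\Gamma$ touches $\rho$, as it does in the example above.

The closest earlier results in higher rank concern $K$-fixed vectors. Weich and Wolf \cite{WW} exclude spherical principal series from $L^2(G/\Gamma)$ when $\Gamma$ has a wandering point at infinity. Edwards, Fraczyk, Lee and Oh \cite{EFLO} exclude positive square integrable eigenfunctions for Zariski dense $\Gamma$ of infinite covolume, building on \cite{FL}. Theorem \ref{thm main} treats all $K$-types and all series. We make no claim about non-tempered quotients, and we do not prove the conjecture for algebraic $H$.

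The argument has three steps. First we bound the Fourier transform of the spectral measure on each series by a Poincar\'e series, see Corollary \ref{cor Poincare}. For this we insert a translation parameter into Harish-Chandra's proof that wave packets are Schwartz functions. It follows that an atom outside the discrete series forces a Poincar\'e series to diverge along a wall of $\af^+$. Next we turn divergence into recurrence for a conformal measure, see Proposition \ref{prop recurrence}. This is the second moment method of \cite{AS}, which was carried out in \cite{BLLO} for regular directions under a balancedness hypothesis; we need neither restriction. Finally we show that recurrence along a wall is impossible. Magnifying the measure at a recurrent point, in the manner of Mostow and Sullivan, yields a product measure, and this contradicts Zariski density. Product structures of this kind come from \cite{EK} and are used in \cite{FL} for finite invariant measures. The conclusion is modelled on Guivarc'h's theorem \cite{Gu} that random walks on non-amenable groups are transient at the spectral radius.

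\section{Notation}\label{sec notation}

We fix an Iwasawa decomposition $G=KAN$, with minimal parabolic subgroup $P=MAN$ and opposite unipotent group $\oN$. The Killing form provides a norm on $\af$ and a metric $d$ on $G/K$. With $o=eK$ we have $d(o,go)=\|\mu(g)\|$ and
\begin{equation}\label{eq Lipschitz}
\|\mu(g_1gg_2)-\mu(g)\|\le\|\mu(g_1)\|+\|\mu(g_2)\|.
\end{equation}
An element of $\af$ is \emph{singular} if some restricted root vanishes on it. For $Y\in\af$ let $Y^+$ be the point of $WY$ in $\af^+$. Then $\dist(Z,WY)=\|Z-Y^+\|$ for $Z\in\af^+$. The letters $c,C$ denote positive constants which may change from line to line.

Harish-Chandra's spherical function $\Xi(g)$ is bounded by $e^{-\rho(\mu(g))}$ times a polynomial in $\|\mu(g)\|$. By \cite{CHH}, the $K$-finite matrix coefficients of a tempered representation are bounded by multiples of $\Xi$. Conversely, such bounds for a dense set of vectors imply temperedness.

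Let $M_1BN_1\supset P$ be the Langlands decomposition of a parabolic subgroup, with $B=\exp\bb$, and let $\delta$ belong to the discrete series of $M_1$. We set
$$\pi_{\delta,\lambda}=\Ind_{M_1BN_1}^G(\delta\otimes e^{i\lambda}\otimes1)\qquad(\lambda\in\bb^*),$$
realized in the compact picture. We write $p_\delta(\lambda)$ for the Plancherel density and $W_\delta$ for the stabilizer of $\delta$ in $N_K(\bb)/Z_K(\bb)$. Every irreducible tempered representation is a summand of some $\pi_{\delta,\lambda}$, and $(M_1,\delta,\lambda)$ is unique up to conjugacy \cite[Ch.~XIV]{K}. The discrete series of $G$ is the case $\bb=0$. The irreducible summands for a fixed $\delta$ form a \emph{series} $\widehat G_\delta$, which maps onto $\bb^*/W_\delta$.

A vector $f$ in a tempered representation $\Pi$ has a spectral measure on the tempered dual. We restrict it to $\widehat G_\delta$, push it to $\bb^*/W_\delta$, and denote by $m_{\delta,f}$ the $W_\delta$-invariant lift to $\bb^*$. If a summand of $\pi_{\delta,\lambda}$ is embedded in $\Pi$ and $f$ is not orthogonal to it, then
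\begin{equation}\label{eq atom}
m_{\delta,f}(\{\lambda\})>0.
\end{equation}

\section{Reading off the spectrum from the Cartan projection}

A \emph{standard Levi subgroup} $L$ is the centralizer in $G$ of an element of $\af^+$. We write $W_L$, $\rho_L$ and $\Cc_L\subset\af$ for its Weyl group, half sum of positive roots and closed positive chamber. We decompose $\af=\af_L\oplus\af^L$ orthogonally, with $\af_L$ the part which is central in $\lf$.

We need the following properties of Harish-Chandra's functions of type $II'$. The class $\Wc(L)$ below consists of their matrix entries.

\begin{prop}[Harish-Chandra]\label{prop II'}
For each standard Levi subgroup $L$ there is a class $\Wc(L)$ of smooth functions $\Phi:\bb^*\times L\to\C$, where the subspace $\af_L\subset\bb\subset\af$ depends on $\Phi$, with the following properties. Put $\Phi^\flat(\lambda,Z)=e^{\rho_L(Z)}\Phi(\lambda,\exp Z)$ for $Z\in\af$.
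\begin{enumerate}
\item $\Phi^\flat(\lambda,Z+Z')=e^{i\lambda(Z')}\Phi^\flat(\lambda,Z)$ for $Z'\in\af_L$.
\item On $\Cc_L$, the function $\Phi^\flat$ and each of its derivatives in $\lambda$ is bounded by a polynomial in $\|Z\|$, locally uniformly in $\lambda$.
\item Let $\beta$ be a simple root of $L$ and let $L'\subset L$ be the standard Levi subgroup obtained by omitting $\beta$. There are finitely many $w\in W_L$, possibly none, functions $\Phi_w\in\Wc(L')$ on $(w\bb)^*\times L'$, and $\epsilon,e>0$ such that
$$\Big|\Phi^\flat(\lambda,Z)-\sum_w\Phi_w^\flat(w\lambda,Z)\Big|\le C\exp(-\epsilon\beta(Z))\,(1+\|Z\|)^{e}\qquad(Z\in\Cc_L),$$
locally uniformly in $\lambda$.
\item For $K$-finite $v,v'$ the function $p_\delta(\lambda)\la\pi_{\delta,\lambda}(g)v,v'\ra$ belongs to $\Wc(G)$.
\end{enumerate}
\end{prop}

For (1)--(3) see \cite[\S\S8--11]{HC2}; the sum in (3) is the constant term. Assertion (4) rests on the Maass--Selberg relations, by which $p_\delta$ cancels the poles of the $c$-functions, see \cite[\S\S25--26]{HC3}. A parallel account of the formalism is given in \cite{BCD}.

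\begin{lemma}\label{lemma packet}
Let $\Phi\in\Wc(L)$ and $\alpha\in C_c^\infty(\bb^*)$, and put
$$I(Y,Z)=\int_{\bb^*}\alpha(\lambda)e^{-i\lambda(Y)}\Phi^\flat(\lambda,Z)\,d\lambda\qquad(Y\in\bb,\ Z\in\Cc_L).$$
For every $n\in\N$ there is a $C$ such that $|I(Y,Z)|\le C(1+\dist(Z,W_LY))^{-n}$.
\end{lemma}

\begin{proof}
We use induction on $\dim\af^L$. Integration by parts and property (2) give, for some $n'$,
\begin{equation}\label{eq crude}
|I(Y,Z)|\le C(1+\|Z\|)^{n'}(1+\|Y\|)^{-2n}.
\end{equation}
By (1), both sides of the asserted inequality are unchanged when the same element of $\af_L$ is added to $Y$ and $Z$. So we may assume $Z\in\af^L$. If $\af^L=0$, then \eqref{eq crude} finishes the proof.

Otherwise $\beta(Z)\ge c\|Z\|$ for one of the finitely many simple roots $\beta$ of $L$. Apply (3) to this root. It gives
$$I(Y,Z)=\sum_wI_w(wY,Z)+J(Y,Z),\qquad |J(Y,Z)|\le Ce^{-c\|Z\|},$$
where $I_w$ is formed from $\Phi_w$ and $\alpha\circ w^{-1}$. Since $\Cc_L\subset\Cc_{L'}$ and $W_{L'}wY\subset W_LY$, the terms $I_w(wY,Z)$ obey the asserted bound by induction. They also satisfy \eqref{eq crude}, and hence so does $J$. The geometric mean of the two bounds for $J$ yields
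$$|J(Y,Z)|\le C(1+\|Z\|)^{-n}(1+\|Y\|)^{-n}\le C(1+\|Z-Y\|)^{-n}.\qedhere$$
\end{proof}

For $Y\in\af$ and $n\in\N$ we introduce the weight
$$\omega_{Y,n}(g)=e^{-\rho(\mu(g))}\big(1+\|\mu(g)-Y^+\|\big)^{-n}.$$

\begin{prop}\label{prop Fourier}
Let $f$ be a $K$-finite vector in a tempered representation $\Pi$. For every series $\widehat G_\delta$, every $\alpha\in C_c^\infty(\bb^*)$ and every $n$ there is a $C$ such that
$$\Big|\int_{\bb^*}e^{i\lambda(Y)}\alpha(\lambda)\,dm_{\delta,f}(\lambda)\Big|\le C\int_G|\la\Pi(g)f,f\ra|\,\omega_{Y,n}(g)\,dg\qquad(Y\in\bb).$$
\end{prop}

\begin{proof}
Let $E$ denote the projection onto the finitely many $K$-types of $f$. For $\phi\in C_c^\infty(\bb^*)$ put
$$k_\phi(g)=\int_{\bb^*}\phi(\lambda)\,\overline{\tr\big(E\pi_{\delta,\lambda}(g)\big)}\,p_\delta(\lambda)\,d\lambda.$$
By the Plancherel theorem \cite{HC3}, $k_\phi$ is a Schwartz function which acts by zero on the other series, and by $c_\delta\sum_{w\in W_\delta}\phi(w\lambda)E$ on $\pi_{\delta,\lambda}$. Here $c_\delta>0$ is a constant. Disintegrating $\Pi$ we obtain
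$$c_\delta|W_\delta|\int_{\bb^*}\phi\,dm_{\delta,f}=\int_Gk_\phi(g)\la\Pi(g)f,f\ra\,dg.$$
Now take $\phi(\lambda)=e^{i\lambda(Y)}\alpha(\lambda)$. For $g\in K\exp(Z)K$, the trace above is a linear combination, with bounded coefficients independent of $\lambda$, of finitely many fixed $K$-finite matrix coefficients evaluated at $\exp Z$. Thus Proposition \ref{prop II'}(4) and Lemma \ref{lemma packet} give $|k_\phi|\le C\omega_{Y,n}$, uniformly in $Y$.
\end{proof}

\begin{cor}\label{cor cone}
Let $H\subset G$ be closed with $L^2(G/H)$ tempered. If a summand of $\pi_{\delta,\lambda_0}$ embeds in $L^2(G/H)$, then $\bb\subset W\cdot\Lc_H$.
\end{cor}

\begin{proof}
Choose a $K$-finite, compactly supported $f$ which is not orthogonal to the summand, and $0\le\alpha\in C_c^\infty(\bb^*)$ with $\alpha(\lambda_0)>0$. The matrix coefficient of $f$ is bounded by $C\Xi$. On its support $\mu(g)$ stays within bounded distance of $\mu(H)$, by \eqref{eq Lipschitz}.

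Suppose that $X\in\bb$ and $X^+\notin\Lc_H$. On that support we then have $\|\mu(g)-tX^+\|\ge c(t+\|\mu(g)\|)$ for all large $t$. The Haar measure has density at most $Ce^{2\rho}$ in polar coordinates. Hence, for large $n$, the bound of Proposition \ref{prop Fourier} at $Y=tX$ tends to zero as $t\to\infty$. The image of $\alpha m_{\delta,f}$ under $\lambda\mapsto\lambda(X)$ is therefore a positive measure on $\R$ whose Fourier transform vanishes at infinity. By Wiener's lemma it has no atoms, in contradiction with \eqref{eq atom}.
\end{proof}

Theorem \ref{thm closed} follows. Indeed, $\bb$ is the split part of a Cartan subalgebra, and successive Cayley transforms in real roots show that it contains a $W$-conjugate of $\bb_0$.

\begin{cor}\label{cor Poincare}
Let $\Gamma\subset G$ be discrete with $L^2(G/\Gamma)$ tempered, and let $\tau$ be a unitary representation of $\Gamma$ on a separable Hilbert space. Then $\Pi=\Ind_\Gamma^G\tau$ is tempered. If $f$ is a $K$-finite continuous section with compact support in $G/\Gamma$, then for all $\delta,\alpha,n$ there is a $C$ such that
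$$\Big|\int_{\bb^*}e^{i\lambda(Y)}\alpha(\lambda)\,dm_{\delta,f}(\lambda)\Big|\le C\sum_{\gamma\in\Gamma}\omega_{Y,n}(\gamma)\qquad(Y\in\bb).$$
\end{cor}

\begin{proof}
Choose a left $K$-invariant $0\le h\in C_c(G)$ with $\|f(x)\|\le\sum_\gamma h(x\gamma)$ for all $x\in G$. Unfolding gives
$$|\la\Pi(g)f,f\ra|\le\sum_{\gamma\in\Gamma}\int_Gh(g^{-1}x\gamma)h(x)\,dx.$$
The right side is a $K$-bi-invariant matrix coefficient of $L^2(G/\Gamma)$, so it is at most $C\Xi(g)$. As such $f$ are dense, $\Pi$ is tempered. The integral of the right side against $\omega_{Y,n}$ equals
$$\sum_\gamma\int_G\int_Gh(x)h(y)\,\omega_{Y,n}(x\gamma y^{-1})\,dx\,dy.$$
Now apply \eqref{eq Lipschitz} and Proposition \ref{prop Fourier}.
\end{proof}

\section{Poincar\'e series along a line}

From now on $G$ and $\Gamma$ are as in Theorem \ref{thm main}. Let $\F=G/P$, and define the Iwasawa cocycle $\sigma:G\times\F\to\af$ by $gk\in K\exp(\sigma(g,kP))N$ for $k\in K$. Recall that $\|\sigma(g,\xi)\|\le\|\mu(g)\|$. We let $G$ act on the finite positive measures on $\F$ by
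$$(g\cdot\nu)(\phi)=\int_\F\phi(g\xi)\,e^{-\rho(\sigma(g,\xi))}\,d\nu(\xi)\qquad(\phi\in C(\F)).$$
This action is weakly continuous. We write $\|\nu\|$ for the total mass.

\begin{lemma}\label{lemma conformal}
There is a probability measure $\nu$ on $\F$ with $\gamma\cdot\nu=\nu$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
By temperedness the spectrum of $-\Delta$ on $\Gamma\backslash G/K$ lies in $[\|\rho\|^2,\infty)$. In particular this space is not compact. By \cite[Theorem 2.1]{S}, whose proof by exhaustion applies equally to orbifolds, it carries a positive solution of $-\Delta\phi=\|\rho\|^2\phi$. By Karpelevich's theorem \cite[Ch.~VIII and XIII]{GJT}, every positive solution on $G/K$ has the form $\phi(go)=\|g^{-1}\cdot\nu\|$ for a unique measure $\nu$. Since $\phi$ is $\Gamma$-invariant, so is $\nu$.
\end{proof}

We fix such a $\nu$. Its support is $\Gamma$-invariant, hence Zariski dense in $\F$. For $\xi=kP$ with $k\in K$ and for $Z\in\af^+$ we write $\xi(Z)=k\exp(Z)o$, and we define the shadows
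$$O_R(\gamma,Z)=\{\xi\in\F\mid d(\xi(Z),\gamma o)\le R\}.$$
The next lemma is a form of the shadow lemma of Sullivan and Quint \cite{Q}. We give the proof because we need it on the walls.

\begin{lemma}\label{lemma shadow}
Let $\gamma\in\Gamma$ and $Z,Z'\in\af^+$.
\begin{enumerate}
\item Let $\xi\in O_R(\gamma,Z)$ and $\xi'=\gamma^{-1}\xi$. Then each of the numbers $\|\mu(\gamma)-Z\|$, $\|\sigma(\gamma,\xi')-Z\|$ and $d\big(\xi(Z+Z'),\gamma(\xi'(Z'))\big)$ is at most $R$.
\item For every Borel function $\phi\ge0$ on $\F$,
$$\int_{O_R(\gamma,Z)}\phi(\gamma^{-1}\xi)\,d\nu(\xi)\le e^{2R\|\rho\|}\,e^{-\rho(\mu(\gamma))}\int_\F\phi\,d\nu.$$
\item There are $R_0,c>0$, independent of $\gamma$, such that
$$\nu\big(O_{R_0}(\gamma,\mu(\gamma))\big)\ge c\,e^{-\rho(\mu(\gamma))}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\in AN$ the function $t\mapsto d(p\exp(tZ')o,\exp(tZ')o)$ is convex and bounded on $[0,\infty)$. Therefore
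\begin{equation}\label{eq convex}
d(p\exp(Z')o,\exp(Z')o)\le d(po,o).
\end{equation}
For (1), let $\xi=kP$ and write $\gamma^{-1}k\exp Z=k'p$ with $k'\in K$ and $p\in AN$. Then $\xi'=k'P$ and $d(po,o)\le R$. The first two bounds follow from $\gamma k'=k\exp(Z)p^{-1}$, and the third from \eqref{eq convex}. Assertion (2) follows from (1) and $\nu=\gamma\cdot\nu$.

For (3), note that $\nu(k\oN P)>0$ for all $k\in K$, by Zariski density of $\supp\nu$. By compactness of $K$ there is a compact set $D\subset\oN$ with $\nu(kDP)\ge c$ for all $k$. Write $\gamma=k_1ak_2$ with $a=\exp\mu(\gamma)$. For $x\in D$ write $axa^{-1}=k'p$ with $k'\in K$ and $p\in AN$. Then $p$ stays in a compact set independent of $\gamma$ and $x$. The point $\xi=\gamma k_2^{-1}xP$ equals $k_1k'P$. By \eqref{eq convex}, $\xi(\mu(\gamma))=k_1k'ao$ is within bounded distance of $k_1k'pao=k_1axo$, and hence of $\gamma o$. So $\gamma k_2^{-1}DP\subset O_{R_0}(\gamma,\mu(\gamma))$ for a suitable $R_0$. Now use (1) and $\nu=\gamma\cdot\nu$ again.
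\end{proof}

For a unit vector $X\in\af^+$ we define the recurrent set
$$\Lambda_X=\{\xi\in\F\mid\liminf_{j\to\infty}d(\xi(jX),\Gamma o)<\infty\},$$
where $j$ runs through the integers.

\begin{prop}\label{prop recurrence}
If $\nu(\Lambda_X)=0$, then
\begin{equation}\label{eq lines}
\sup_{Z\in\af}\ \sum_{\substack{\gamma\in\Gamma\\ \dist(\mu(\gamma),Z+\R X)\le1}}e^{-\rho(\mu(\gamma))}<\infty.
\end{equation}
\end{prop}

\begin{proof}
For $T\in\N$ let $s(Z,T)$ be the finite sum obtained from the one in \eqref{eq lines} by replacing the line with the segment $Z+[0,T]X$. Put $s(T)=\sup_Zs(Z,T)$. We have to show that $s(T)$ is bounded. For $Z\in\af^+$ consider the counting function
$$n^R_{Z,T}=\sum_{j=0}^T\sum_{\gamma\in\Gamma}\mathbf 1_{O_R(\gamma,Z+jX)}.$$
As $\Gamma$ is discrete, the inner sum is bounded in terms of $R$ alone. The constants below may depend on $R$, but not on $Z$ or $T$.

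By Lemma \ref{lemma shadow}(1), an element $\gamma$ contributes only if $\mu(\gamma)$ is within distance $R$ of $Z+[0,T]X$, and then for at most $2R+1$ values of $j$. The $R$-neighborhood of this segment is covered by a bounded number of translates of its $1$-neighborhood. Hence Lemma \ref{lemma shadow}(2) gives
\begin{equation}\label{eq first}
\int n^R_{Z,T}\,d\nu\le C\,s(T).
\end{equation}
Suppose that $\xi$ lies in both $O_R(\gamma,Z+jX)$ and $O_R(\gamma',Z+j'X)$, where $j\le j'$. By Lemma \ref{lemma shadow}(1) we have $\gamma^{-1}\xi\in O_{2R}(\gamma^{-1}\gamma',(j'-j)X)$. Thus
$$n^R_{Z,T}(\xi)^2\le2\sum_{j,\gamma}\mathbf 1_{O_R(\gamma,Z+jX)}(\xi)\;n^{2R}_{0,T}(\gamma^{-1}\xi),$$
and the argument for \eqref{eq first} yields
\begin{equation}\label{eq second}
\int(n^R_{Z,T})^2\,d\nu\le C\,s(T)\int n^{2R}_{0,T}\,d\nu.
\end{equation}

Now fix $R=R_0+3$, and let $Z\in\af$ with $s(Z,T)>0$. For each $\gamma$ in this sum choose $t_\gamma\in[0,T]$ with $\|\mu(\gamma)-Z-t_\gamma X\|\le1$. Let $\gamma_1$ have the least $t_\gamma$, and put $Z_1=\mu(\gamma_1)\in\af^+$. Each $\mu(\gamma)$ is then within distance $3$ of $Z_1+jX$ for some integer $j\in[0,T]$, so that $O_{R_0}(\gamma,\mu(\gamma))\subset O_R(\gamma,Z_1+jX)$. Lemma \ref{lemma shadow}(3), the Cauchy--Schwarz inequality and \eqref{eq second} give
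$$s(Z,T)^2\le C\Big(\int n^R_{Z_1,T}\,d\nu\Big)^2\le C\,s(T)\int n_T\,d\nu,\qquad n_T:=n^{2R}_{0,T}.$$
The first inequality shows that $s(T)$ is finite. Taking the supremum over $Z$ we obtain $s(T)\le C\int n_T\,d\nu$. On the other hand, \eqref{eq second} with radius $2R$ and \eqref{eq first} with radius $4R$ give $\int n_T^2\,d\nu\le Cs(T)^2$. By the Paley--Zygmund inequality,
$$\nu\{\xi\mid n_T(\xi)\ge c\,s(T)\}\ge c.$$
The functions $n_T$ increase with $T$. If $s(T)$ were unbounded, they would tend to infinity on a set of positive measure. Such a set is contained in $\Lambda_X$.
\end{proof}

\section{Application of Zariski density}

Let $X\in\af^+$ be a singular unit vector and put $a_t=\exp(tX)$. Let $L=Z_G(X)$, let $Q=LU\supset P$ be the corresponding parabolic subgroup, and let $\oU$ be opposite to $U$. Put $\F_L=Q/P\subset\F$. The map $(x,\zeta)\mapsto x\zeta$ identifies $\oU\times\F_L$ with an open subset $\F^\circ\subset\F$. For a measure $\eta$ on $\F_L$ we have
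\begin{equation}\label{eq fibre}
u\cdot\eta=\eta\quad(u\in U),\qquad a_t\cdot\eta=e^{-t\rho(X)}\eta.
\end{equation}

To a finite measure $\nu'$ on $\F$ we attach the Radon measure $\tilde\nu'=e^{\rho(\sigma(x,\zeta))}\nu'|_{\F^\circ}$ on $\oU\times\F_L$. Let $\kappa$ be its projection to $\oU$ and let $\eta_x$ be the conditional probability measures on $\F_L$. These data are determined, almost everywhere, by
\begin{equation}\label{eq disintegration}
\nu'|_{\F^\circ}=\int_{\oU}x\cdot\eta_x\,d\kappa(x).
\end{equation}
We call $\nu'$ \emph{split} if $\eta_x$ is almost everywhere independent of $x$.

\begin{lemma}\label{lemma zoom}
If $\nu(\Lambda_X)>0$, then $g\cdot\nu$ is split for some $g\in G$.
\end{lemma}

\begin{proof}
Finitely many $K$-translates of $\F^\circ$ cover $\F$. After conjugating $\Gamma$ by an element of $K$ we may thus assume that $\nu(\Lambda_X\cap\F^\circ)>0$. Let $\kappa$ and $\eta_x$ be the data of $\nu$. For $\xi=x\zeta$ the rays $\xi(tX)$ and $xa_to$ stay within bounded distance, by \eqref{eq convex}. Hence the sequence $\Gamma xa_j$, $j\in\N$, has a convergent subsequence in $\Gamma\backslash G$ for all $x$ in a set of positive $\kappa$-measure.

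Let $D\subset\oU$ be the exponential of a closed ball about $0$, for a Euclidean norm which makes the root spaces orthogonal. The sets $D_j=a_jDa_{-j}$ are symmetric and decrease to $\{e\}$. If $xD_i$ meets $yD_j$ and $j\ge i$, then $yD_j\subset xD_i^3$. Vitali's covering argument therefore shows that the maximal function
$$x\mapsto\sup_j\ \kappa(xD_j^3)^{-1}\int_{xD_j}|\phi|\,d\kappa$$
satisfies the weak type $(1,1)$ inequality. By approximation with continuous functions it follows that, for every bounded Borel function $\phi$ and $\kappa$-almost every $x$,
\begin{equation}\label{eq Lebesgue}
\int_{xD_j}|\phi-\phi(x)|\,d\kappa=o\big(\kappa(xD_j^3)\big)\qquad(j\to\infty).
\end{equation}

We apply this to the balls of integer radius and to the functions $\phi(y)=\eta_y(\psi)$, with $\psi$ in a countable dense subset of $C(\F_L)$. Choose $x$ such that \eqref{eq Lebesgue} holds in all these cases and such that, along a subsequence, $a_{-j}x^{-1}\gamma_j\to g$ for suitable $\gamma_j\in\Gamma$ and $g\in G$. Along this subsequence
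$$\nu_j:=a_{-j}x^{-1}\cdot\nu=a_{-j}x^{-1}\gamma_j\cdot\nu\longrightarrow\nu_\infty:=g\cdot\nu.$$
By \eqref{eq fibre} and \eqref{eq disintegration}, the data $\kappa_j,\eta^j$ of $\nu_j$ are as follows. The measure $\kappa_j$ is the image of $e^{j\rho(X)}\kappa$ under $y\mapsto y'=a_{-j}x^{-1}ya_j$, and $\eta^j_{y'}=\eta_y$. Since the $\nu_j$ converge, the numbers $\kappa_j(D^3)$ are bounded. Thus \eqref{eq Lebesgue} gives
$$\int_D|\eta^j_{y'}(\psi)-\eta_x(\psi)|\,d\kappa_j(y')\longrightarrow0.$$
In the limit, $\tilde\nu_\infty(\chi\otimes\psi)=\tilde\nu_\infty(\chi\otimes1)\,\eta_x(\psi)$ for all $\chi\in C_c(\oU)$. So $\nu_\infty$ is split.
\end{proof}

\begin{lemma}\label{lemma not split}
A non-zero measure $\nu'$ which is fixed by a Zariski dense subgroup $\Gamma'\subset G$ is not split.
\end{lemma}

\begin{proof}
Suppose that \eqref{eq disintegration} holds with $\eta_x=\eta$ for all $x$, and consider the closed subgroup
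$$S=\{l\in L\mid l\cdot\eta\in\R_{>0}\,\eta\}.$$
Whenever $g\in G$, $x\in\oU$ and $gx\in\oU Q$, we write $gx\in g[x]\,l(g,x)\,U$ with $g[x]\in\oU$ and $l(g,x)\in L$. These are rational maps. For $\gamma\in\Gamma'$ the map $x\mapsto\gamma[x]$ is a homeomorphism from its domain $\Omega_\gamma\subset\oU$ onto $\Omega_{\gamma^{-1}}$. From $\gamma\cdot\nu'=\nu'$ and \eqref{eq fibre} we get
$$\int_{\Omega_\gamma}\gamma[x]\cdot\big(l(\gamma,x)\cdot\eta\big)\,d\kappa(x)=\int_{\Omega_{\gamma^{-1}}}x\cdot\eta\,d\kappa(x).$$
By uniqueness of conditional measures $l(\gamma,x)\in S$ for almost all $x\in\Omega_\gamma$. By continuity this holds for all $x\in\Omega_\gamma\cap\supp\kappa$.

Let $\Mc$ be a minimal non-empty closed $\Gamma'$-invariant subset of the image of $\supp\nu'$ in $G/Q$. It is Zariski dense. So is each of its non-empty relatively open subsets, because finitely many $\Gamma'$-translates of such a subset cover $\Mc$ and the flag variety is irreducible. Viewing $\oU$ as the open cell of $G/Q$, we have $\Mc\cap\oU\subset\supp\kappa$. Hence $l(\cdot,\cdot)$ takes values in $S$ on a Zariski dense subset of $G\times\oU$. As $l(g,e)=g$ for $g\in L$, the group $S$ is Zariski dense in $L$. Its Lie algebra $\sfr$ is therefore an ideal of $\lf$.

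Since $X$ is singular, $\lf$ has a non-compact simple ideal $\lf_1$. We claim that $\lf_1\subset\sfr$. If not, then $[\sfr,\lf_1]=0$, so the identity component of $S$ acts trivially on $\lf_1$. For $\gamma\in\Gamma'$ the rational map $x\mapsto\Ad(l(\gamma,x))|_{\lf_1}$ is then locally constant on $\Mc\cap\Omega_\gamma$, and hence constant. By Zariski density of $\Gamma'$ we obtain the identity of rational maps
$$\Ad(l(g,x))|_{\lf_1}=\Ad(l(g,e))|_{\lf_1}.$$
Take $g=\exp(sE)$ and $x=\exp(tF)$ with $E\in\uf$ and $F\in\overline\uf$. Then $l(g,e)=e$. Differentiating at $t=0$ and then at $s=0$, we find that the $\lf$-component of $[E,F]$ centralizes $\lf_1$. Hence $[E,F]$ is orthogonal to $\lf_1=[\lf_1,\lf_1]$ for the Killing form. This form is invariant and pairs $\uf$ and $\overline\uf$ perfectly, so $\lf_1$ commutes with $\uf$ and $\overline\uf$. Thus $\lf_1$ is a non-zero proper ideal of the simple Lie algebra $\gf$. This contradiction proves the claim.

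The connected subgroup $L_1$ with Lie algebra $\lf_1$ is therefore contained in $S$. The homomorphism $l\mapsto\|l\cdot\eta\|$ is trivial on it. Averaging over $K_1=K\cap L_1$ we obtain
$$1=\int_{\F_L}\int_{K_1}e^{-\rho(\sigma(l,k\zeta))}\,dk\,d\eta(\zeta)\qquad(l\in L_1).$$
Now $\F_L$ is the product of the flag manifolds of the simple factors of $L$, and $\sigma(l,\zeta)$ depends only on the component of $\zeta$ which belongs to $L_1$. Moreover, $\rho$ restricts on $\af\cap\lf_1$ to the half sum for $L_1$, because $\lf_1$ acts on $\uf$ with trace zero. The inner integral is thus the value at $l$ of the function $\Xi$ of the group $L_1$. This function tends to zero at infinity, a contradiction.
\end{proof}

\begin{prop}\label{prop walls}
The bound \eqref{eq lines} holds for every singular unit vector $X\in\af^+$.
\end{prop}

\begin{proof}
The measure $g\cdot\nu$ is fixed by $g\Gamma g^{-1}$. Lemmas \ref{lemma zoom} and \ref{lemma not split} therefore give $\nu(\Lambda_X)=0$, and Proposition \ref{prop recurrence} applies.
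\end{proof}

\begin{theorem}\label{thm density}
Let $\Pi=\Ind_\Gamma^G\tau$ and $f$ be as in Corollary \ref{cor Poincare}. Let $\widehat G_\delta$ be a series, let $0\le\alpha\in C_c^\infty(\bb^*)$, and let $X\in\bb$ be a singular unit vector. Then the image of $\alpha m_{\delta,f}$ under $\lambda\mapsto\lambda(X)$ has a continuous density on $\R$.
\end{theorem}

\begin{proof}
Let $\varphi(t)$ be the Fourier transform of this image. By Corollary \ref{cor Poincare}, for $n\ge2$,
$$\int_0^\infty|\varphi(t)|\,dt\le C\sum_{\gamma\in\Gamma}e^{-\rho(\mu(\gamma))}\big(1+\dist(\mu(\gamma),\R X^+)\big)^{2-n}.$$
Cover $\af$ by the $1$-neighborhoods of the lines $Z+\R X^+$, with $Z$ in a lattice orthogonal to $X^+$. By Proposition \ref{prop walls} the right side is at most $C\sum_Z(1+\|Z\|)^{2-n}$, which is finite for large $n$. As $\varphi(-t)=\overline{\varphi(t)}$, we conclude that $\varphi\in L^1(\R)$.
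\end{proof}

\begin{cor}\label{cor necessity}
Every irreducible subrepresentation of $\Ind_\Gamma^G\tau$ belongs to the discrete series of $G$.
\end{cor}

\begin{proof}
Such a subrepresentation is tempered, hence a summand of some $\pi_{\delta,\lambda}$. Suppose that $\bb\ne0$. Then $\bb$ contains a singular unit vector: if $\bb\neq\af$ all its elements are singular, and if $\bb=\af$ we use that $\dim\af\ge2$. By Theorem \ref{thm density}, $m_{\delta,f}$ has no atoms for a dense set of vectors $f$. This contradicts \eqref{eq atom}.
\end{proof}

The converse is a standard limit argument, based on a theorem of Fraczyk and Gelander \cite{FG}. It asserts that a discrete subgroup of infinite covolume in a connected center-free simple Lie group of real rank at least two has conjugates which converge to the trivial subgroup.

\begin{prop}\label{prop sufficiency}
Every discrete series representation $\pi$ of $G$ which is trivial on $\Gamma_c$ occurs in $\Pi=L^2(G/\Gamma)$ with infinite multiplicity.
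\end{prop}

\begin{proof}
As $\Pi$ is tempered, $\Gamma$ has infinite covolume. Applying \cite{FG} to its image in the adjoint group, we find $g_j\in G$ such that each compact set meets $g_j\Gamma g_j^{-1}$ only inside $\Gamma_c$ when $j$ is large. Let $\Pi_0=L^2(G/\Gamma_c)$, and for $h\in C_c(G/\Gamma_c)$ put
$$h_j(g\Gamma)=\sum_{\gamma\in\Gamma/\Gamma_c}h(g\gamma g_j^{-1}).$$
Then $\la\Pi(g)h_j,h'_j\ra=\la\Pi_0(g)h,h'\ra$ for $g$ in a given compact set and $j$ large. Both representations are tempered, so for every $k$ in the reduced $C^*$-algebra of $G$,
$$\la\Pi(k)h_j,h'_j\ra\longrightarrow\la\Pi_0(k)h,h'\ra.$$
Passing to determinants, we see that the rank of $\Pi(k)$ is at least that of $\Pi_0(k)$. Take the Schwartz function $k(g)=\overline{\la\pi(g)v,v\ra}$, with $v\ne0$ a $K$-finite vector. In any tempered representation its rank is the multiplicity of $\pi$. In $\Pi_0$ this multiplicity is $\dim\pi=\infty$.
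\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Combine Corollary \ref{cor necessity} for trivial $\tau$ with Proposition \ref{prop sufficiency}. For the last assertion apply Theorem \ref{thm HC} to $G$ and to its adjoint group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor forms}]
By Kuga's lemma the space in question is the kernel of the Casimir operator on $\Hom_K(\bigwedge^q(\gf/\kf),L^2(G/\Gamma))$. The irreducible unitary representations which can contribute to it are those with $H^q(\gf,K;\pi)\ne0$, see \cite[II.3.1]{BW}. They have trivial infinitesimal character and so are finite in number. Hence they contribute only as subrepresentations. A discrete series representation has no cohomology outside the degree $\frac12\dim G/K$, and those with trivial infinitesimal character do have cohomology in that degree \cite[II.5.3]{BW}. The assertion now follows from Theorem \ref{thm main}.
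\end{proof}

\end{document}
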